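\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tX}{\widetilde X}
\newcommand{\hN}{\widehat N}
\newcommand{\hV}{\widehat V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
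\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}

\title[Gromov's Critical Rate of Decay Conjecture]{Failure of Gromov's Critical Rate of Decay Conjecture for Scalar Curvature in Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an orientable open $4$-manifold that carries complete metrics of positive scalar curvature, all of which satisfy $\liminf d^2R\leq\frac34-\eps$ at infinity for a fixed $\eps>0$. This disproves Gromov's critical rate of decay conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An open manifold can admit a complete metric of positive scalar curvature without admitting one of uniformly positive scalar curvature. The standard example, due to Gromov--Lawson \cite{GL}, is $\R^2\times T^{n-2}$. The two conditions separate at the scale-invariant rate of decay, which is measured by
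$$
C_\infty(g):=\liminf_{p\to\infty}d_g(p_0,p)^2R_g(p).
$$
Gromov predicted that one constant in each dimension marks the transition.

\medskip
\noindent\textbf{Gromov's critical rate of decay conjecture \cite[\S3.6.1]{Gromov}.}
For each $n$ there is $C_n>0$ such that the following hold for every orientable open $n$-manifold admitting a complete metric of positive scalar curvature.
\begin{enumerate}[label=(G\arabic*)]
\item For every $C<C_n$ it admits such a metric with $C_\infty>C$.
\item If it admits such a metric with $C_\infty>C_n$, then it admits a complete metric of uniformly positive scalar curvature.
\end{enumerate}
\medskip

Balacheff--Gil Moreno de Mora Sard\`a--Sabourau \cite{BGS} proved (G2) for $n=3$ with the constant $64\pi^2$. Chen \cite{Chen} lowered this to $\frac23$. She also constructed metrics on $\R^2\times T^{n-2}$ with $C_\infty$ arbitrarily close to $\frac{n-1}n$, and conjectured that $C_n=\frac{n-1}n$. Wang--Zhu established (G2) with this constant, first for $4\leq n\leq7$ \cite{WZ1} and then in all dimensions \cite{WZ2}. These results leave (G1) open. We show that it fails.

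\begin{theorem}\label{thm:main}
There are an orientable open $4$-manifold $X$ and a constant $\eps>0$ such that $X$ admits complete metrics of positive scalar curvature, and every such metric $g$ satisfies
$$
C_\infty(g)\leq\tfrac34-\eps.
$$
\end{theorem}

\begin{corollary}\label{cor:main}
No constant $C_4$ satisfies both \textup{(G1)} and \textup{(G2)}.
\end{corollary}

We do not determine the best $\eps$, and we do not treat (G1) in other dimensions. Homology has integer coefficients unless indicated otherwise. Mean curvature is signed so that the boundary of a Euclidean ball has $H>0$.

The manifold $X$ is a Gibbons--Hawking space over $S^1\times\R^2$, and the cross-section of its end is a Heisenberg nilmanifold. Let $\tX$ be its infinite cyclic cover and $x:\tX\to\R$ the lifted circle coordinate. The preimage of the axis $\R\times\{0\}$ is a chain of spheres $\cC$, called the \emph{core}. A metric violating Theorem~\ref{thm:main} comes with a smooth proper function $r$ on $X$ such that
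\begin{equation}\label{eq:hyp}
r\geq1,\qquad|\nabla r|\leq1,\qquad R_g\geq\bigl(\tfrac34-\eps\bigr)r^{-2}.
\end{equation}
We lift $g$ and $r$ to $\tX$, put $\lambda:=\log r$, and study the following hypersurfaces.

\begin{definition}\label{def:sep}
A \emph{$(k,a,r_*)$-separator} with regularity constant $C_0$ is the smooth boundary $Z$ of a bounded open subset of $\tX$ containing $\{|x|\leq k,\ r\leq a\}$, subject to two conditions.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $\varphi\in C_c^\infty(Z\cap\{r<r_*\})$,
$$
\int_Z2|\nabla\varphi|^2+R_Z\varphi^2\geq\int_ZV\varphi^2,\qquad
V:=\bigl(\tfrac5{12}-3\eps\bigr)r^{-2}+\tfrac13|\nabla^Z\lambda|^2.
$$
\item If $p\in Z$ and $d(p,\cC)\leq\frac12$, then in normal coordinates $Z\cap B(p,C_0^{-1})$ is a graph of $W^{2,8}$ norm at most $C_0$.
\end{enumerate}
\end{definition}

Theorem~\ref{thm:main} follows from two volume estimates for separators.

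\begin{theorem}\label{thm:existence}
Assume \eqref{eq:hyp}. There is $C_0$, depending only on $g$ and $r$, with the following property. For every $a$ there is $C_a$ such that, for all integers $k\geq1$ and all $r_*\geq C_a$, some $(k,a,r_*)$-separator with regularity constant $C_0$ satisfies
$$
\Vol(Z)\leq C_a\,k\,r_*^{4/3}.
$$
\end{theorem}

\begin{theorem}\label{thm:obstruction}
There is an absolute constant $\eps>0$ for which the following holds. Assume \eqref{eq:hyp} and fix $C_0$. There are $a,c>0$ such that, whenever $c^{-1}\leq r_*^{1/15}\leq ck$, every $(k,a,r_*)$-separator with regularity constant $C_0$ satisfies
$$
\Vol(Z)\geq c\,r_*^{43/30}.
$$
\end{theorem}

Our starting point is the work of You--Zhang \cite{YZ} on open $3$-manifolds with $R\geq0$. They obtain separating surfaces of low genus by showing that otherwise an outward variation of domains would push the Robin constant past its a priori bound. The estimate behind this is a bound on the boundary flux of a Dirichlet Green function, uniform in the domain, which comes from a Riccati inequality along Green levels. We adapt both steps. Their Evans potential deformation also supplies the metric on $X$.

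For Theorem~\ref{thm:existence}, the quantity varied is $\int r^{2/3}H^2$ plus a small multiple of the area. If condition (i) failed at a minimizer, moving outward with the speed of a first eigenfunction would lower it. This is a variational form of the Geroch monotonicity used in \cite{HI,CLX}, and it does not need Gauss--Bonnet.

For Theorem~\ref{thm:obstruction}, one may picture $Z$ as an arch with toroidal cross-sections. Its two legs meet the core in $\{x<-k\}$ and $\{x>k\}$. The deck transformation acts on the cross-sections by a shear, so the tori at the feet of the legs differ in shape by a factor of order at least $k$. We slice $Z$ by weighted minimal discs and annuli and apply Riccati inequalities along their Green levels. Since the constant in \eqref{eq:hyp} is nearly critical, all lengths on the tori grow almost exactly like $r^{1/4}$. The shapes therefore change very slowly, and the legs cannot join below height $r_*$. Legs of that height have large volume.

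Weighted slicing goes back to Schoen--Yau \cite{SY}, and Brendle--Hung \cite{BH} used it to bound lengths on boundary tori. The idea of converting the minimizing property of a $\mu$-bubble into a Robin eigenvalue bound is taken from \cite{WZ1}; see also \cite{Chen2}.

Section~\ref{sec:X} constructs $X$, and Section~\ref{sec:variation} proves Theorem~\ref{thm:existence}. The two-dimensional estimates are collected in Section~\ref{sec:surfaces} and applied to separators in Section~\ref{sec:tori}, which proves Theorem~\ref{thm:obstruction}. Section~\ref{sec:main} deduces the main results.

\section{The four-manifold and its cyclic cover}\label{sec:X}

\subsection{A complete metric of positive scalar curvature}

Give $\R^2$ the metric $d\varrho^2+j(\varrho)^2dy^2$, where $j$ is concave, equals $\varrho$ near $0$, and is a positive constant for large $\varrho$. Its Gauss curvature $K\geq0$ has compact support. Let $\phi$ be the radial solution of $\Delta\phi=K/8$ that equals $1$ near the origin. Then $\phi\geq1$, and $\phi$ is harmonic and grows linearly at infinity. On $Y=\R/\Z\times\R^2$, the complete metric
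$$
g_Y:=\phi^4(dx^2+d\varrho^2+j^2dy^2)
$$
has scalar curvature $\phi^{-5}(2\phi-1)K\geq0$ and is flat near the axis. It is nonparabolic because $\int^\infty(j\phi^2)^{-1}d\varrho<\infty$. This is an explicit case of the deformation in \cite{YZ}.

Let $o=(0,0)\in Y$, and let $\Psi\geq1$ solve $\Delta\Psi=-2\pi\delta_o$. There is a circle bundle over $Y\setminus\{o\}$ with a connection $\vartheta$ satisfying $d\vartheta=*d\Psi$. Adding one point over $o$ gives an oriented manifold $X$. Since $g_Y$ is flat near $o$, the Gibbons--Hawking metric \cite{GH}
$$
g_0:=\Psi g_Y+\Psi^{-1}\vartheta^2
$$
extends smoothly to $X$.

\begin{proposition}\label{prop:psc}
The manifold $X$ admits a complete metric with $R>0$.
\end{proposition}

\begin{proof}
The metric $g_0$ is complete because $\Psi\geq1$. Put $w=\Psi^{-1}|\nabla\log\Psi|_{g_Y}^2$. In the submersion formula for $R_{g_0}$, the base $\Psi g_Y$ contributes $\Psi^{-1}R_{g_Y}+\frac32w$, the fiber length contributes $-w$, and $d\vartheta$ contributes $-\frac12w$. Thus $R_{g_0}=\Psi^{-1}R_{g_Y}$, which is nonnegative and not identically zero. By Kazdan's theorem \cite{Kazdan}, a complete metric with $R\geq0$ and $\Ric\not\equiv0$ can be replaced by a complete metric with $R>0$.
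\end{proof}

\subsection{Topology of the cover}

The cover $\tX$ maps properly onto $\R\times\R^2$ with connected fibers, so it has one end. Let $\sigma$ be the deck transformation with $x\circ\sigma=x+1$. The preimage of $[i,i+1]\times\{0\}$ is a sphere $e_i$. Put
$$
\cC:=\bigcup_{i\in\Z}e_i,\qquad E:=\tX\setminus\cC.
$$

\begin{lemma}\label{lem:topology}
\begin{enumerate}[label=\textup{(\roman*)}]
\item The space $E$ is homotopy equivalent to $T^2$, and $H_1(E)$ has a basis $\mathbf y,\mathbf z$ with $\sigma_*\mathbf y=\mathbf y+\mathbf z$ and $\sigma_*\mathbf z=\mathbf z$.
\item A $2$-cycle lying in a two-sided hypersurface of $\tX$ has zero intersection number with every $e_i$.
\item If a $2$-chain $D$ has boundary in $E$ and $D\cdot e_i=0$ for all $i$, then $[\partial D]=0$ in $H_1(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The quotient $E/\sigma$ is a circle bundle of Euler number $\pm1$ over $T^2\times(0,\infty)$, which gives (i).

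The manifold $\tX$ deformation retracts onto $\cC$, and the $e_i$ intersect according to the definite lattice $A_\infty$; compare \cite{AKL}. A cycle as in (ii) has self-intersection zero, so it is null-homologous.

Finally, intersection numbers give the duality isomorphism $H_2(\tX,E)\cong H_c^2(\cC)=\bigoplus_i\Z$. This proves (iii).
\end{proof}

The \emph{degree} $\deg T$ of a closed oriented surface $T\subset E$ is its class in $H_2(E)\cong\Z$. We call $T$ \emph{essential} if $\deg T\neq0$.

\section{Separators by domain variation}\label{sec:variation}

\subsection{The admissible class}

Assume \eqref{eq:hyp}. Put $r_c:=\max_\cC r$; we may suppose $a\geq r_c+4$. In this section $C_a$ denotes constants independent of $k$ and $r_*$.

For a large $\varrho_0=\varrho_0(a)$, round the corners of $\{|x|<k+\frac12,\ \varrho<\varrho_0\}$. This gives a smooth domain $\Omega_0\supset\{|x|\leq k,\ r\leq a\}$ with
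$$
\Per(\Omega_0)\leq C_ak,\qquad|H_{\partial\Omega_0}|\leq C_a,\qquad r\leq C_a\text{ on }\Omega_0.
$$
In $\{r\leq r_c+3\}$, its boundary is $\{|x|=k+\frac12\}$, whose mean curvature is bounded by some $\Lambda_0\geq8$ depending only on $g$ and $r$. Choose a smooth bounded function $\Lambda\geq\Lambda_0$ of $r$ such that
\begin{equation}\label{eq:Lambda}
\Lambda=\Lambda_0\text{ on }\{r\leq r_c+1\},\qquad
\Lambda\geq H_{\partial\Omega_0},\qquad|\nabla\Lambda|\leq\Lambda^2/8.
\end{equation}
This is possible because the last condition only says that $1/\Lambda$ is $\frac18$-Lipschitz.

Let $\cU$ be a regular open sublevel set of $r$ containing $\{r\leq2r_*+1\}$. Choose a smooth function $b\geq0$ of $r$ that vanishes on $\{r\leq2r_*\}$ and satisfies $H+b>\Lambda$ on the levels of $r$ near $\partial\cU$. Put $\eta:=\eps(2r_*)^{-4/3}$ and
$$
\cP(\Omega):=\Per(\Omega)+\int_\Omega b,\qquad G:=H+b,\qquad
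\cE(\Omega):=\int_{\partial\Omega}r^{2/3}G^2+\eta\,\cP(\Omega).
$$
A bounded set $\Omega$ of finite perimeter with $\Omega_0\subset\Omega\subset\cU$ is \emph{admissible} if
\begin{equation}\label{eq:admissible}
\cP(\Omega)\leq\cP(\Omega')+\int_{\Omega\setminus\Omega'}\Lambda
\end{equation}
for all bounded $\Omega'$ with $\Omega_0\subset\Omega'\subset\cU$.

\begin{lemma}\label{lem:class}
\begin{enumerate}[label=\textup{(\roman*)}]
\item The boundary of an admissible set is a closed $W^{2,8}$ hypersurface in $\cU$ with $0\leq G\leq\Lambda$. It satisfies Definition~\ref{def:sep}\textup{(ii)} with a constant depending only on $g$ and $r$.
\item Let $\Omega_1$ be a bounded $W^{2,8}$ domain between $\Omega_0$ and $\cU$ that satisfies \eqref{eq:admissible} for all competitors $\Omega'\subset\Omega_1$. Then some admissible $\Omega^*$ has $\cE(\Omega^*)\leq\cE(\Omega_1)$.
\item The functional $\cE$ attains its minimum among admissible sets, and the minimum is at most $C_ak$.
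\end{enumerate}
\end{lemma}

\begin{proof}
(i) An admissible set avoids a fixed collar of $\partial\cU$. Otherwise, by the divergence theorem for $\nabla r/|\nabla r|$, removing its part in the collar would violate \eqref{eq:admissible}.

Since $\partial\Omega_0$ is smooth, an admissible set minimizes perimeter locally up to a constant times the volume of the symmetric difference. In dimension four such sets have $C^{1,\alpha}$ boundary, with uniform local estimates \cite{Tamanini,Maggi}. Their mean curvature is bounded, so elliptic estimates give uniform local $W^{2,8}$ bounds. In $\{r<r_c+1\}$ we have $b=0$ and $\Lambda=\Lambda_0$, so the bounds near the core depend only on $g$ and $r$.

Outward variations give $G\geq0$, and inward variations give $G\leq\Lambda$ off $\partial\Omega_0$. Almost everywhere on the contact set, $G=H_{\partial\Omega_0}\leq\Lambda$.

We shall also use the following remark. A subset of $\cU$ with finite perimeter and uniform local estimates has compact boundary. It is then bounded, because $\tX$ has one end.

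(ii) Let $\Omega^*$ minimize $\cP$ among sets between $\Omega_1$ and $\cU$. It is bounded by the remark. For any competitor $\Omega'$, submodularity gives
$$
\cP(\Omega^*)\leq\cP(\Omega'\cup\Omega_1)
\leq\cP(\Omega')+\cP(\Omega_1)-\cP(\Omega'\cap\Omega_1)
\leq\cP(\Omega')+\int_{\Omega_1\setminus\Omega'}\Lambda.
$$
Thus $\Omega^*$ is admissible. Its function $G$ vanishes off $\partial\Omega_1$ and agrees with that of $\Omega_1$ almost everywhere on the contact set. Since $\cP(\Omega^*)\leq\cP(\Omega_1)$, the claim follows.

(iii) The bound follows from (ii) with $\Omega_1=\Omega_0$. A minimizing sequence subconverges locally in $C^1$ and weakly in $W^{2,8}$. The limit is bounded by the remark. It is admissible, and $\cE$ is lower semicontinuous under this convergence.
\end{proof}

\subsection{The outward variation}

\begin{proposition}\label{prop:variation}
Let $Z$ be a boundary component of a minimizer $\Omega$ of $\cE$, and set
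$$
U:=\frac{G^2}2+\frac{G\,\partial_\nu r}{3r}+\frac{\eta}{2r^{2/3}},\qquad
J:=-\Delta_Z-|A|^2-\Ric(\nu,\nu)+\partial_\nu b.
$$
Then $J+U\geq0$ as a quadratic form on $H^1(Z)$.
\end{proposition}

\begin{proof}
Suppose that the first eigenvalue of $J+U$ is negative. The normal $\nu$ is only of class $W^{1,8}$, so we move $Z$ along a smooth vector field $\mathbf v$ whose restriction to $Z$ is $W^{1,8}$-close to $\nu$. Put $\mu:=\langle\mathbf v,\nu\rangle$ and $W:=\mathbf v^\top/\mu$.

For small $v\in W^{2,8}(Z)$, let $Z_v$ be obtained by flowing each point $p$ for time $v(p)$. Let $\mathcal G(v)$ be the function $H+b$ of $Z_v$, pulled back to $Z$. In flow-box coordinates $\mathcal G$ is a quasilinear elliptic operator, and it is a $C^1$ map from $W^{2,8}$ to $L^8$. With $\varphi=\mu v$,
$$
D\mathcal G(0)v=J\varphi+\varphi\langle W,\nabla G\rangle
$$
as distributions. This is the usual variation formula when $Z$ is smooth, and it extends by approximation.

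The quadratic form of $J+U+\langle W,\nabla G\rangle$ differs from that of $J+U$ by $-\int G\dv(\varphi^2W)$. This is $o(1)\|\varphi\|_{H^1}^2$ as $\mathbf v\to\nu$. Hence its first eigenvalue $\kappa$ and normalized eigenfunction $\varphi$ converge to those of $J+U$, the latter in $H^1$. In particular, $\kappa<0$. By De Giorgi--Nash--Moser theory, $\varphi$ is continuous and positive.

For a large constant $m$, the operator $D\mathcal G(0)+(U+m)\mu:W^{2,8}\to L^8$ is injective and Fredholm of index zero. The inverse function theorem therefore gives a $C^1$ path $v_t$ solving
$$
\mathcal G(v_t)+(U+m)\mu v_t=G+t(\kappa+m)\varphi.
$$
Uniqueness for the linearized equation gives $\mu\dot v_0=\varphi$. Since $W^{2,8}\subset C^0$, the equation shows that
\begin{equation}\label{eq:Gt}
\mathcal G(v_t)=G+t(\kappa-U)\varphi+o(t)\qquad\text{in }L^\infty.
\end{equation}

For small $t>0$ the hypersurfaces $Z_{v_s}$, $0\leq s\leq t$, foliate an outer collar of $Z$. Let $\Omega_t$ be the union of $\Omega$ and this collar. Where $G\geq\frac9{10}\Lambda$, we have $U\geq\Lambda^2/4$, while \eqref{eq:Lambda} shows that $\Lambda$ changes at rate at most $\Lambda^2\varphi/4$. Elsewhere $\Lambda-G$ has a positive lower bound. Thus \eqref{eq:Gt} gives $H+b\leq\Lambda$ on all leaves when $t$ is small.

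For $\Omega_0\subset\Omega'\subset\Omega_t$, the divergence theorem for the unit normal of the foliation gives
$$
\cP(\Omega_t)\leq\cP(\Omega'\cup\Omega)+\int_{\Omega_t\setminus(\Omega'\cup\Omega)}\Lambda
\leq\cP(\Omega')+\int_{\Omega_t\setminus\Omega'}\Lambda.
$$
The second inequality uses submodularity and the admissibility of $\Omega$. Lemma~\ref{lem:class}(ii) now yields $\cE(\Omega_t)\geq\cE(\Omega)$.

On the other hand, \eqref{eq:Gt} and the definition of $U$ give
$$
\frac d{dt}\Big|_{t=0}\cE(\Omega_t)
=\int_Z2\kappa\,r^{2/3}G\varphi-r^{2/3}G^2b\varphi+G^2\dv(r^{2/3}\varphi W).
$$
The integral of the last term tends to zero as $\mathbf v\to\nu$. If $G\not\equiv0$, the derivative is thus negative for suitable $\mathbf v$, a contradiction. If $G\equiv0$, then \eqref{eq:Gt} gives $H+b<0$ on the leaves with $s>0$. Hence $\cP(\Omega_t)<\cP(\Omega)$, contrary to \eqref{eq:admissible}.
\end{proof}

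\begin{proof}[Proof of Theorem~\ref{thm:existence}]
Let $Z$ be the whole boundary of a minimizer. Then $\Vol(Z)\leq\cE/\eta\leq C_akr_*^{4/3}$. On $\{r<2r_*\}$ we have $G=H$, and the Gauss equation gives
$$
2(J+U)=-2\Delta_Z+R_Z-\Bigl(R_g+|A|^2-\frac{2H\,\partial_\nu r}{3r}-\frac\eta{r^{2/3}}\Bigr).
$$
Since $|A|^2\geq H^2/3$ and $(\partial_\nu r)^2\leq1-|\nabla^Zr|^2$, the bracket is at least
$$
R_g-\frac{(\partial_\nu r)^2}{3r^2}-\frac\eps{r^2}\geq V+\eps r^{-2}.
$$
A sufficiently close smooth $W^{2,8}$ approximation of $Z$ is the required separator.
\end{proof}

\section{Weighted surfaces and Green level analysis}\label{sec:surfaces}

\subsection{Weighted minimizers}

For a function $f$ on a Riemannian manifold, write
$$
P_f:=R-2\Delta f-|\nabla f|^2.
$$
Let $S$ be a two-sided stable critical hypersurface of $\int_Se^{f_1}-\int_\Omega he^{f_1}$ in a manifold $N$. We allow $S$ to be closed or to have free boundary on a totally geodesic $\partial N$. Let $e^{f_2}$ be the first eigenfunction of its stability operator, with Neumann boundary condition. The second variation formula and the Gauss equation give the standard slicing inequality
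\begin{equation}\label{eq:slicing}
P^S_{f_1+f_2}\geq P^N_{f_1}+|A|^2+|\nabla f_2|^2+h^2+2\partial_\nu h.
\end{equation}

Now let $N$ be a compact oriented $3$-manifold with totally geodesic boundary. Every class $\xi\in H^1(N)\cong H_2(N,\partial N)$ has a representative minimizing $\int e^{f_1}$, which we call an \emph{$f_1$-minimizer}. It is a smooth embedded surface, with multiplicities, meeting $\partial N$ orthogonally \cite{Gruter}. Each component $B$ minimizes in its own class and has geodesic boundary. With $f=f_1+f_2$, integration by parts gives
\begin{equation}\label{eq:spectralB}
\int_B4|\nabla\varphi|^2+2K\varphi^2\geq\int_BP_f^B\varphi^2+2\int_{\partial B}\varphi^2\partial_nf_1.
\end{equation}

Minimizers of codimension one are calibrated \cite{Federer}, so they remain minimizing in covers. Let $O$ cover a relatively open subset of $N$, and suppose that $\xi$ vanishes on $O$. The lifted minimizer is then a sum of minimizing boundaries. Removing the superlevel sets of a function $\zeta$ from the sets they bound, and using the coarea formula, we get
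\begin{equation}\label{eq:sheet}
\int_{B'}e^{f_1}\zeta\leq\int_Oe^{f_1}|\nabla\zeta|.
\end{equation}
Here $B'$ is any connected piece of the lift, and $\zeta\geq0$ is Lipschitz with compact support, which may meet the boundary.

\subsection{Parallel sets}

The next estimate follows the method of Pogorelov, Colding--Minicozzi and Castillon \cite{Pogorelov,CM,Castillon}. Let $S$ be a complete oriented surface with a $C^2$ metric. Let $\Gamma$ be a point or a simple closed curve, of length $\ell\geq0$. Write $d$ for the distance to $\Gamma$ and $\chi(t)$ for the Euler characteristic of $\{d\leq t\}$.

\begin{lemma}\label{lem:parallel}
For $s>0$ and $p\geq1$, put $w:=(1-d/s)_+$ and
$$
\Xi:=\frac{4p\ell}s+\frac{4\pi p}s\int_0^s\chi(t)(1-t/s)^{2p-1}dt.
$$
Then $\int Kw^{2p}\leq\Xi$. Suppose in addition that $\varphi=w^p$ satisfies $\int\gamma|\nabla\varphi|^2+(2K+\delta)\varphi^2\geq\int W\varphi^2$, with $\delta\geq0$. Then
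\begin{equation}\label{eq:parallel}
\int Ww^{2p}+\frac{(8-\gamma)p^2-4p-\delta s^2}{s^2}\int_{\{d<s\}}w^{2p-2}\leq2\Xi.
\end{equation}
\end{lemma}

\begin{proof}
The length $l(t)$ of $\{d=t\}$ satisfies $l(0+)=2\ell$ and Fiala's inequality $l'\leq2\pi\chi(t)-\int_{\{d\leq t\}}K$ in the sense of distributions \cite{Hartman,ST}. Multiply by $\frac{2p}s(1-t/s)^{2p-1}$ and integrate by parts. The result is
$$
\int Kw^{2p}+\frac{2p(2p-1)}{s^2}\int_{\{d<s\}}w^{2p-2}\leq\Xi,
$$
which gives both assertions.
\end{proof}

If $\Gamma$ is homologically nontrivial, then $\chi\leq0$, and so $\Xi\leq4p\ell/s$.

\begin{corollary}\label{cor:torus}
Let $T$ be a closed connected oriented surface such that $\int\frac83|\nabla\varphi|^2+(2K+\delta)\varphi^2\geq0$ for all $\varphi$. Suppose that $\delta s^2\leq\frac1{48}$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $\Gamma$ be a simple closed curve of length at most $s$. If some loop in $\{d\leq s\}$ has nonzero intersection number with $\Gamma$, then $T$ is a torus of diameter at most $5s$.
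\item If $T$ is a torus of diameter at most $s$, then its first positive Laplace eigenvalue is at least $cs^{-2}$, where $c>0$ is absolute.
\end{enumerate}
\end{corollary}

\begin{proof}
For $p=1$ and any radius at most $4s$, the numerator in \eqref{eq:parallel} is at least $1$.

(i) Use radius $4s$. If $\chi\leq-1$ almost everywhere on $(s,2s)$, then $2\Xi\leq2-\pi<0$, which is impossible. So for some $t\in(s,2s)$ the surface $\{d\leq t\}$ has positive genus and Euler characteristic zero. It is therefore a closed torus and equals $T$.

(ii) Taking $\Gamma$ to be a systole gives $\Area(T)\leq Cs\operatorname{sys}(T)$. Next let $\Gamma$ bound a disc, and use the inradius of the disc as the radius. Then $\chi\leq0$ below this radius, so the disc has area at most $Cs\ell$.

If all boundary curves of a domain are contractible, then the domain or its complement is covered by the discs they bound. Otherwise its perimeter is at least $\operatorname{sys}(T)$. Thus the Cheeger constant is at least $c/s$, and Cheeger's inequality applies.
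\end{proof}

\subsection{Dirichlet Green levels}

Let $\eps\leq\frac1{120}$. In this subsection $B$ is a compact disc or annulus with geodesic boundary. It carries smooth functions $f=f_1+f_2$, $\tau\in[0,1]$ and $r=e^\lambda$, with $|\nabla r|\leq2$, such that
\begin{equation}\label{eq:H}
P_f\geq\max\Bigl\{\frac1{3r^2},\ \bigl(\tfrac34-6\eps\bigr)|\nabla\lambda|^2\Bigr\}+\tau|\nabla f_1|^2+|\nabla f_2|^2.
\end{equation}
Write the metric as $e^{2\omega}(dt^2+d\theta^2)$ with $\theta\in\R/\Z$. On an annulus, $t\in[0,t_1]$, and we assume $t_1\geq1$. On a disc, $t\in(-\infty,t_1]$, and $t_1-t$ is the Dirichlet Green function with a chosen pole.

A bar denotes the mean in $\theta$, and $\ell(t)$ is the length of the level $t$. Define the flux
$$
q:=(\bar\omega+\bar f)'.
$$
With the subscript $0$ referring to the flat metric,
\begin{equation}\label{eq:liouville}
-2\Delta_0(\omega+f)=e^{2\omega}P_f+|\nabla_0f|^2,\qquad
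-2q'\geq\overline{e^{2\omega}P_f}+(\bar f')^2.
\end{equation}
Thus $q$ decreases. Its final value is $q(t_1)=\int_{\{t=t_1\}}\partial_nf$. Its initial value is $q(-\infty)=2\pi$ on a disc, and $q(0)=-\int_{\{t=0\}}\partial_nf$ on an annulus.

Put
$$
\mathfrak m:=\int_B(K-\Delta f)+\int_{\partial B}|\partial_nf|.
$$
Then $|q|\leq\mathfrak m$. By \eqref{eq:H} and \eqref{eq:liouville}, the integral $\int_Br^{-2}$ and the Dirichlet energies of $f_1,f_2,\lambda$ are at most $C\mathfrak m$.

\begin{lemma}\label{lem:osc}
On every cylinder $[t-1,t]\times\R/\Z$ in $B$, the flat $L^1$ norm of $\omega-\bar\omega(t)$ is at most $C(\mathfrak m+\sqrt{\mathfrak m})$. If $\mathfrak m$ is smaller than an absolute constant, then
$$
e^{\bar\omega(t)}\leq\ell(t)\leq Ce^{\bar\omega(t)}\qquad\text{for all }t.
$$
\end{lemma}

\begin{proof}
Put $\psi=\omega+f$. Its Laplacian and Neumann data form a measure of total variation $\mathfrak m$. The function $\psi-\bar\psi$ is the potential of this measure for the Neumann Green kernel on the nonzero Fourier modes in $\theta$. That kernel is bounded by $C(1+\log^+(1/\operatorname{dist}))$. Together with $|\bar\psi'|\leq\mathfrak m$ and the Poincar\'e inequality for $f$, this proves the first assertion.

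For small $\mathfrak m$, Jensen's inequality bounds $\int e^{2(\psi-\bar\psi)}d\theta$ on every level, as in \cite{BM}. The trace Moser--Trudinger inequality bounds $\int e^{-2(f-\bar f)}d\theta$. Cauchy--Schwarz gives the upper bound for $\ell(t)$, and the lower bound is Jensen's inequality.
\end{proof}

\subsubsection{The Riccati inequality on a disc}

\begin{proposition}\label{prop:disc}
Let $B$ be a disc with $\partial_nf>0$. Then $\mathfrak m=2\pi$, $0<q\leq2\pi$, and the functions
$$
q\exp\bigl(\tfrac23\bar\lambda-\tfrac12\bar\omega\bigr),\qquad
q\exp\bigl(\tfrac87\bar\lambda-2\bar\omega-\bar f_1\bigr)
$$
are nonincreasing.
\end{proposition}

\begin{proof}
The first claims follow from Gauss--Bonnet and the end values of $q$. Write $F=\bar f'$, $F_2=\bar f_2'$ and $l=\bar\lambda'$. Then $\bar\omega'=q-F$ and $-2q'\geq\frac7{10}l^2+F^2+F_2^2$. Multiplied by $2q$, the two logarithmic derivatives are
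\begin{align*}
2q'+\tfrac43ql+qF-q^2&\leq\bigl(\tfrac{40}{63}+\tfrac14-1\bigr)q^2<0,\\
2q'+\tfrac{16}7ql+2q(F+F_2)-4q^2&\leq\bigl(\tfrac{640}{343}+2-4\bigr)q^2<0.\qedhere
\end{align*}
\end{proof}

\subsubsection{The Riccati inequality on an annulus}

The next proposition is where the constant $\frac34$ is critical. It fixes $\eps$ for the rest of the paper.

\begin{proposition}\label{prop:annulus}
There is an absolute $\eps>0$ such that, for every $C_1\geq1$, the following holds when $M$ is large and $c_1$ is small in terms of $C_1$. Let $B$ be an annulus as above, and suppose that for some $s>0$,
$$
s\leq r\leq C_1Ms,\qquad\tau=1\text{ on }\{C_1s\leq r\leq Ms/C_1\},
$$
$$
|\partial_nf|\leq C_1/r,\qquad\operatorname{Length}(\partial B)\leq c_1s.
$$
Then
$$
\ell(t_1)e^{-\bar\lambda(t_1)/4}\leq M^{1/40}\,\ell(0)e^{-\bar\lambda(0)/4}.
$$
\end{proposition}

\begin{proof}
In this proof $c$ and $C$ are absolute, and $C'$ depends on $C_1$. Gauss--Bonnet gives $\mathfrak m\leq2C_1c_1$, so Lemma~\ref{lem:osc} applies. Put
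$$
F:=\bar f',\qquad l:=\bar\lambda',\qquad m:=e^{\bar\omega-\bar\lambda},\qquad\zeta:=\bar\omega-\tfrac14\bar\lambda.
$$
We must bound $\zeta(t_1)-\zeta(0)$. Averaging the two terms in the maximum in \eqref{eq:H}, and using Jensen's inequality, we get
\begin{equation}\label{eq:crude}
-q'\geq\tfrac16l^2+\tfrac1{12}m^2+\tfrac12F^2,\qquad(\log m)'=q-F-l.
\end{equation}
Thus $\int m^2dt\leq C\mathfrak m$, and $\log m$ has bounded oscillation on unit intervals. Hence $m$ is small. By Lemma~\ref{lem:osc}, $r$ varies by at most a factor of two on each level. Consequently $\tau=1$ on the level whenever $\bar\lambda$ lies in
$$
I:=[\log(2C_1s),\ \log(Ms/2C_1)].
$$
On these levels, $|\nabla f_1|^2+|\nabla f_2|^2\geq\frac12|\nabla f|^2$ gives
\begin{equation}\label{eq:sharp}
-q'\geq\bigl(\tfrac38-3\eps\bigr)l^2+\tfrac34F^2.
\end{equation}

The function $q$ changes sign at most once. We treat the initial interval $[0,t_*]$ on which $q\geq0$, if there is one. The remaining interval is handled by reversing $t$. Put
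$$
Q:=q+\tfrac18m,\qquad\Theta:=\log(8Q/m)\geq0,\qquad\mathcal D:=(Q^2+F^2+l^2)/Q.
$$
The boundary condition and Lemma~\ref{lem:osc} give $\Theta(0)\leq C'$. Also $|\zeta'|\leq C\mathcal D$, and
\begin{equation}\label{eq:Theta}
-Q\Theta'=-q'+q^2-qF-ql.
\end{equation}
Write $ql=Ql-ml/8$ and use \eqref{eq:crude}. The remaining quadratic form in $(q,F,l,m)$ is positive definite, so
\begin{equation}\label{eq:D}
c\,\mathcal D\leq(\bar\lambda-\Theta)',\qquad
\int_0^{t_*}\mathcal D\,dt\leq C\log M+C'.
\end{equation}

Let $t_a$ be the last time in $[0,t_*]$ at which $\bar\lambda\leq\min I$, or $0$ if there is none. Let $t_b$ be the first time in $[t_a,t_*]$ at which $\bar\lambda\geq\max I$, or $t_*$ if there is none. By \eqref{eq:D},
$$
\Theta(t_a)+\int_0^{t_a}\mathcal D\,dt\leq C',\qquad
\int_{t_b}^{t_*}\mathcal D\,dt\leq C'+C\,\Theta(t_b).
$$

On $(t_a,t_b)$, inequality \eqref{eq:sharp} holds. With $b_1=l-\frac43q$ and $b_2=F-\frac23q$, completing squares in \eqref{eq:Theta} gives
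$$
-Q\Theta'\geq\tfrac38b_1^2+\tfrac34b_2^2-3\eps l^2,\qquad\zeta'=-\tfrac14b_1-b_2.
$$
By \eqref{eq:D}, therefore,
$$
\Theta(t_b)+\int_{t_a}^{t_b}\frac{b_1^2+b_2^2}Q\,dt\leq C'+C\eps\log M.
$$
Apply Cauchy--Schwarz on $[t_a,t_b]$, using $Q\leq\mathcal D$, and add the other two intervals:
$$
\int_0^{t_*}|\zeta'|\,dt\leq C\sqrt\eps\log M+C'\sqrt{\log M}.
$$
It suffices to choose $\eps$ with $2C\sqrt\eps\leq\frac1{50}$, and then $M$ large.
\end{proof}

\section{Tori in a separator}\label{sec:tori}

Fix $C_0$ and a $(k,a,r_*)$-separator $Z$. Constants $c,C$ may depend on $g,r,\eps,C_0$. We choose a large ratio $M$, and then a scale $r_0>r_c$ that is large in terms of $M$. Constants $C_M$ may also depend on $M$. None of these choices depends on $k,a,r_*$ or $Z$.

\subsection{Levels and collars}

By Definition~\ref{def:sep}(i) and \cite{FCS}, there is $\rho>0$ on $Z\cap\{r<r_*\}$ with $R_Z-2\Delta\rho/\rho\geq V$. Equivalently,
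\begin{equation}\label{eq:rho}
P_{\log\rho}\geq V+|\nabla\log\rho|^2.
\end{equation}

There are $M_0>1$, $h_0\in(0,1)$ with $8h_0^2M_0^2\leq\eps$, and a smooth decreasing bijection $\mathfrak h:(1,M_0)\to\R$ such that
\begin{equation}\label{eq:profile}
\begin{aligned}
-\mathfrak h'(s)&=\tfrac14(\mathfrak h-1)^2+(\mathfrak h-1)+\tfrac\eps2s^{-2}&&\text{where }\mathfrak h\geq1,\\
-\mathfrak h'(s)&=\tfrac18(h_0-\mathfrak h)^2+\tfrac\eps4s^{-2}&&\text{where }\mathfrak h\leq h_0.
\end{aligned}
\end{equation}
Indeed, the solution of the first equation issuing from $+\infty$ reaches $1$ at a finite $s_1$, because $(e^s(\mathfrak h-1))'\leq-\frac\eps2e^ss^{-2}$. Solve the second equation for $h_0-\mathfrak h$, with value zero at $s_1+1$. It blows up at a finite $M_0$ that does not depend on $h_0$. Then choose $h_0$ and interpolate. Note that $\mathfrak h^2+2\mathfrak h'\geq\frac14\mathfrak h^2-C$.

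Take $M>4M_0$ and put $r_j:=M^jr_0$. Let $j_*$ be the largest index with $M_0r_{j_*}\leq r_*/2$. For $j\leq j_*$, set $h:=r_j^{-1}\mathfrak h(r/r_j)$ and minimize $\int_{\partial\Omega}\rho-\int_\Omega\rho h$ in the band $\{r_j<r<M_0r_j\}$ of $Z$, as in \cite{CL}. A slight generic change of $r_0$, which affects no estimate, makes these bands smooth. We obtain smooth domains
$$
Z\cap\{r\leq r_j\}\subset Z_j\subset Z\cap\{r<M_0r_j\}.
$$
We call $\Sigma_j:=\partial Z_j\subset E$ the $j$th \emph{level}. A component $T$ of $\Sigma_j$ has \emph{scale} $r_T:=r_j$.

By \eqref{eq:slicing} and \eqref{eq:rho}, some function $f$ on $T$ satisfies $P_f\geq\frac12|\nabla f|^2+\frac14h^2-Cr_T^{-2}$. Hence, on $T$ and on its covers,
\begin{equation}\label{eq:T}
\int\tfrac83|\nabla\varphi|^2+2K\varphi^2\geq\int\bigl(\tfrac14h^2-Cr_T^{-2}\bigr)\varphi^2
\end{equation}
for compactly supported $\varphi$.

Let $\zeta\geq0$ have compact support in the band. Comparing $Z_j$ with the sets obtained by removing or adding $\{\zeta>t\}$, and integrating in $t$, gives
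\begin{equation}\label{eq:trace}
\int_{\Sigma_j}\rho\zeta\leq\int_{Z_j}\rho(|\nabla\zeta|+h\zeta),\qquad
\int_{\Sigma_j}\rho\zeta\leq\int_{Z\setminus Z_j}\rho(|\nabla\zeta|-h\zeta).
\end{equation}

Let $N$ be either $Z_j$ or $N_j:=\overline{Z_{j+1}\setminus Z_j}$. The components of $\Sigma_j\subset\partial N_j$ are called \emph{inner}. All other boundary components, in either case, are called \emph{outer}. Put
$$
\beta:=\frac{h_0}{3r_T}\text{ on an outer }T,\qquad\beta:=-\frac2{r_T}\text{ on an inner }T.
$$
On $Z_j$ put $\tau=0$. On $N_j$ choose a smooth $\tau\in[0,1]$ that equals $1$ for $2M_0r_j\leq r\leq r_{j+1}/2$ and vanishes unless $M_0r_j<r<r_{j+1}$.

Form $\hN$ by attaching a product collar $T\times[0,L_T]$ to each boundary component, where $L_T=\eta_0r_T$ and $\eta_0\leq\frac1{100}$ is small. Extend $r$ and $\tau$ constantly along the collars, and put $\beta$ on their free ends. For homological purposes we identify $\hN$ with $N$.

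\begin{lemma}\label{lem:collar}
The metric of $\hN$ and the function $r$ can be smoothed in an arbitrarily thin neighborhood of $\partial N$, with $|\nabla r|\leq2$, so that
\begin{equation}\label{eq:form}
\int_{\hN}(3-\tau)|\nabla\varphi|^2+(R-\hV)\varphi^2-2\int_{\partial\hN}\beta\varphi^2\geq\eps\int_{\hN}\frac{\varphi^2}{r^2}
\end{equation}
for all $\varphi$. Here $\hV\leq4r^{-2}$ is smooth and dominates the maximum in \eqref{eq:H}. Moreover, there is a smooth $f_1$ with
\begin{equation}\label{eq:weight}
P_{f_1}\geq\hV+\tau|\nabla f_1|^2,\qquad\partial_nf_1=\beta.
\end{equation}
\end{lemma}

\begin{proof}
Put $\mathbf a=\nabla\varphi-\varphi\nabla\log\rho$ and $\mathbf p=\frac12(\mathbf a+\nabla\varphi)$. The weighted mean curvature of a level is $h$. So \eqref{eq:rho} gives
\begin{multline}\label{eq:form0}
\int_N(3-\tau)|\nabla\varphi|^2+(R-V)\varphi^2+2\int_{\partial N}H\varphi^2\\
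\geq\int_N2|\mathbf a|^2+(1-\tau)|\nabla\varphi|^2+2\int_{\rm outer}h\varphi^2-2\int_{\rm inner}h\varphi^2.
\end{multline}
Where $\tau=0$, the integrand on the right is at least $\frac83|\mathbf p|^2$.

In the band of an outer level put $u=(h_0/r_T-h)_+$. In the band of an inner level put $u=(h-1/r_T)_+$. Apply \eqref{eq:trace} on the side of $N$, with $\zeta=u\varphi^2/\rho$ there. Since $4u|\varphi||\mathbf p|\leq\frac83|\mathbf p|^2+\frac32u^2\varphi^2$, we get
$$
2\int_{\Sigma}u\varphi^2\leq\int_{N\cap\{u>0\}}\tfrac83|\mathbf p|^2+\bigl(2|\nabla u|+\tfrac32u^2\pm2hu\bigr)\varphi^2,
$$
with the plus sign for an outer level. By \eqref{eq:profile} and $8h_0^2M_0^2\leq\eps$, the bracket is at most $\eps r^{-2}$ in both cases. The sets $\{u>0\}$ are disjoint and lie in $\{\tau=0\}$. Thus the right side of \eqref{eq:form0} is at least
$$
-\eps\int_N\frac{\varphi^2}{r^2}+\int_{\rm outer}\frac{2h_0}{r_T}\varphi^2-\int_{\rm inner}\frac2{r_T}\varphi^2.
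$$

On each collar apply \eqref{eq:T} slice by slice. Let $\beta_0$ be $h_0/r_T$ on an outer collar and $-1/r_T$ on an inner one, so that $\beta_0>\beta$. For $\eta_0$ small,
$$
\int_0^{L_T}\bigl(3\varphi'^2-Cr_T^{-2}\varphi^2\bigr)+2\beta_0\varphi(0)^2\geq2\beta\varphi(L_T)^2.
$$
Set $\hV=V-3\eps r^{-2}$ on $N$ and $\hV=3r^{-2}$ on the collars. We have proved \eqref{eq:form} for the unsmoothed metric, with $2\eps$ on the right and with $2\int_{\partial N}H\varphi^2$ included in the scalar curvature term.

Miao's mollifications \cite{Miao} converge uniformly to this metric. Their scalar curvature is the sum of a bounded function and an approximation of the measure $2H\,dA_{\partial N}$. Smoothing the metric, $r$ and $\hV$ in a thin strip therefore changes the form by $o(1)\|\varphi\|^2_{H^1}$. G\aa rding's inequality absorbs this error, and \eqref{eq:form} follows.

Let $\varphi_0>0$ be the first eigenfunction of the left side of \eqref{eq:form}, and put $\mathbf b=\nabla\log\varphi_0$. Let $w>0$ be the principal eigenfunction of
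$$
-2\Delta+2(1-\tau)\langle\mathbf b,\nabla\,\cdot\,\rangle+R-\hV-(1-\tau)|\mathbf b|^2,\qquad\partial_nw=\beta w.
$$
Multiply its equation by $w$ and integrate. The eigenvalue times $\int w^2$ equals the left side of \eqref{eq:form} at $w$, minus $\int(1-\tau)|\nabla w-w\mathbf b|^2$. By the ground state substitution, that left side exceeds $\int(3-\tau)|\nabla w-w\mathbf b|^2$. The eigenvalue is therefore positive. Since $2\langle\mathbf b,\nabla f_1\rangle-|\mathbf b|^2\leq|\nabla f_1|^2$, the function $f_1=\log w$ satisfies \eqref{eq:weight}.
\end{proof}

\subsection{Essential components are small tori}

\begin{proposition}\label{prop:small}
Every essential component $T$ of a level is a torus of diameter at most $15r_T^{19/20}$.
\end{proposition}

\begin{proof}
We work in $\hN$ for $N=Z_j$, where $r_j=r_T$.

\emph{Step 1: a disc through the core.}
For the weight \eqref{eq:weight}, inequality \eqref{eq:spectralB} with $\varphi=1$ shows that every component of a minimizer is a sphere or a disc. The kernel of $H_1(\Sigma_j;\Q)\to H_1(Z_j;\Q)$ is Lagrangian, and it is thus spanned by boundaries of discs. Those boundaries that lie in $T$ span a Lagrangian subspace of $H_1(T;\Q)$. If they all vanished in $H_1(E)$, cup products of classes from $H^1(E)$ would vanish on $T$, and $\deg T$ would be zero. By Lemma~\ref{lem:topology}(iii), there are a disc $D_0$ with boundary in $T$ and an index $i$ such that $D_0\cdot e_i\neq0$.

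Let $\psi\in[0,1]$ be a cutoff that equals $1$ within distance $\frac18$ of $e_i$ and $0$ beyond distance $\frac14$. By \eqref{eq:form}, the problem
$$
-4\Delta\phi+(R-\hV)\phi=\psi,\qquad\partial_n\phi=\tfrac12\beta\phi
$$
has a positive solution, and $\eps\int\phi^2r^{-2}\leq\int\psi\phi$. Definition~\ref{def:sep}(ii) bounds the volume of the support of $\psi$ in $Z$. Hence
\begin{equation}\label{eq:mass}
\int_{\hN}\phi^2r^{-2}\leq C.
\end{equation}
Near $e_i$, the metric has uniform H\"older bounds and $R$ is bounded in $L^4$. Local elliptic estimates give $C^{-1}\leq\phi\leq C$, with a uniform H\"older bound, within distance $\frac1{16}$ of $e_i$.

Put $f_1=2\log\phi$. Then $P_{f_1}\geq\hV$ and $\partial_nf_1=\beta$, so an $f_1$-minimizer in the class of $D_0$ again consists of spheres and discs. The components that do not end over $T$ have null-homologous total boundary. By Lemma~\ref{lem:topology}(ii), they contribute nothing to the intersection number with $e_i$. Thus some disc $D$, with boundary $\Gamma$ over $T$, contains a point $p\in e_i$. Let $\ell$ be the length of $\Gamma$.

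\emph{Step 2: the Green function with pole $p$.}
By \eqref{eq:slicing}, $D$ satisfies \eqref{eq:H} with $\tau=0$. Regularity for almost minimizers \cite{Tamanini} shows that $p$ has a neighborhood in $D$ that is uniformly bi-Lipschitz to a Euclidean disc of fixed small radius.

Let $t_0$ be the last time at which $\{t\leq t_0\}$ lies in the concentric disc of half that radius. By the distortion theorem for quasiconformal maps, the levels with $t\in[t_0-1,t_0]$ surround a disc of fixed radius. On this cylinder, $\iint e^\omega\geq c$ and $\iint e^{2\omega}\leq C$. So $\omega\geq-C$ on a subset of flat measure at least $c$, and Lemma~\ref{lem:osc} gives $\bar\omega(t_0)\geq-C$. Also $\bar\lambda(t_0)\leq C$ and $\bar f_1(t_0)\geq-C$.

Both functions in Proposition~\ref{prop:disc} are therefore at most $C$ for $t\geq t_0$. We have $q\geq q(t_1)=\beta\ell$, $e^{\bar\omega(t_1)}\leq\ell$ and $\bar\lambda(t_1)\geq\log r_T$. Consequently,
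\begin{equation}\label{eq:discbounds}
\ell\leq Cr_T^{2/3},\qquad
e^{2\bar\omega+\bar f_1}\geq c\,\ell\,r_T^{-1}e^{8\bar\lambda/7}\quad(t\geq t_0).
\end{equation}

\emph{Step 3: weighted area near $\Gamma$.}
Put $s=r_T^{19/20}$, and let $D_s=\{d<s\}$, where $d$ is the distance to $\Gamma$ in $D$. This set lies in the product collar. Apply \eqref{eq:parallel} to the double of $D$, with $\gamma=4$, $\delta=0$, exponent $2$ and radius $2s$. Here $\chi\leq0$, because the parallel sets miss the pole and its mirror image. We obtain $\Area(D_s)\leq C\ell s$.

Thus $\min(d/s,1)$ has Dirichlet energy at most $C\ell/s$. Its mean is therefore at most $\frac14$ on each level with $t\geq t_1-cs/\ell$. Three quarters of such a level lie in $D_s$, where $\lambda\geq\log r_T$. In particular $t>t_0$, and the energy bound for $\lambda$ gives $\bar\lambda\geq\log r_T-C$.

Now use \eqref{eq:discbounds}, Lemma~\ref{lem:osc} and the energy bound for $f_1$. On at least half of each unit cylinder in this range, $e^{2\omega+f_1}\geq c\,\ell r_T^{1/7}$. There are at least $cs/\ell$ such cylinders, so
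\begin{equation}\label{eq:arealower}
\int_{D_s}\phi^2\geq c\,s\,r_T^{1/7}.
\end{equation}

\emph{Step 4: a second short loop.}
Suppose that every loop in the $3s$-neighborhood of $\Gamma$ in $T$ has zero intersection number with $\Gamma$. Then the class dual to $D$ vanishes on the product of this neighborhood with $(L_T-3s,L_T]$. By \eqref{eq:sheet} and \eqref{eq:mass}, we get $\int_{D_s}\phi^2\leq Cr_T^2/s$. Since $\frac{19}{10}+\frac17>2$, this contradicts \eqref{eq:arealower} for large $r_0$. So there is a loop with nonzero intersection number, and Corollary~\ref{cor:torus}(i), with radius $3s$, completes the proof.
\end{proof}

For an essential component $T$, the map $H_1(T;\R)\to H_1(E;\R)$ is an isomorphism. We use it to regard the stable norm $\|\cdot\|_T$ of $T$ as a norm on $H_1(E;\R)$. On a two-torus, the stable norm of a primitive class is the length of a shortest simple closed geodesic in that class \cite{Hedlund}.

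Choose a basis $\alpha_1,\alpha_2$ of $H_1(T)$ realizing the successive minima. Then, for large $r_0$,
\begin{equation}\label{eq:basis}
\|\alpha_i\|_T\leq r_T^{24/25},\qquad
\|u_1\alpha_1+u_2\alpha_2\|_T\geq c\sum_i|u_i|\,\|\alpha_i\|_T.
\end{equation}

\subsection{Matching the tori}

We now work in $\hN$ for $N=N_j$. Call $f_1$ an \emph{allowed weight} if $P_{f_1}\geq\hV$ and $|\partial_nf_1|\leq2/r_T$ over each boundary component $T$.

\begin{lemma}\label{lem:annuli}
Let $T$ be an essential component of $\partial N_j$, let $\alpha\in\{\alpha_1,\alpha_2\}$, and let $f_1$ be an allowed weight. Some component $B$ of an $f_1$-minimizer is an annulus with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item One boundary circle lies over $T$, represents $\pm\alpha$, and has length at most $C\|\alpha\|_T$.
\item The other lies over a different component and has length at most $C_M\|\alpha\|_T$.
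\end{enumerate}
\end{lemma}

\begin{proof}
Write $\ell_0=\|\alpha\|_T$ and $L=L_T$. Choose $0\neq\xi\in H^1(E)$ with $\xi(\alpha)=0$, and take an $f_1$-minimizer dual to $\xi$. Its boundary over $T$ is nonzero in $H_1(T)$, so the same is true for some component $B$. Since $\xi$ vanishes on $B$, some boundary circle $\Gamma$ of $B$ over $T$ represents $\pm\alpha$. Let $\ell$ be its length.

\emph{Step 1: an area bound in the collar.}
Let $\widetilde T$ be the cover of $T$ with fundamental group $\langle\alpha\rangle$. Apply Lemma~\ref{lem:parallel} to a lift of the shortest geodesic in the class $\alpha$, with $p=2$ and radius $4L$. By \eqref{eq:T},
$$
\int Kw^4\leq C\ell_0/L,\qquad\int w^2\leq C\ell_0L.
$$
Let $\psi$ be the product of $w^2$ and a cutoff in the collar variable that vanishes on $[0,L/4]$ and equals $1$ on $[L/2,L]$. On its support, $P_{f_1}\geq0$ reads $2\Delta f_1+|\nabla f_1|^2\leq2K$. Multiplying by $\psi^2$ and integrating gives $\int|\nabla f_1|^2\psi^2\leq C\ell_0$.

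Now apply \eqref{eq:sheet} with $\zeta=e^{-f_1}\psi^2$:
$$
\int_{B'}\psi^2\leq\int|\nabla\psi^2|+\psi^2|\nabla f_1|\leq C\ell_0L.
$$
Pieces of $B$ in the collar lift injectively, because $\xi$ vanishes on $B$. Also, the diameter of $T$ is much smaller than $L$. Hence each intrinsic ball of $B$ with center on $\Gamma$ and radius $L/2$ has area at most $C\ell_0L$.

\emph{Step 2: the length of $\Gamma$.}
Apply the first variation formula to $\varphi^2$ times a cutoff of the parallel vector field in each collar. This gives
\begin{equation}\label{eq:traceB}
\int_{\partial B}\varphi^2\leq C\int_Br^{-1}\varphi^2+|\varphi||\nabla\varphi|+|A|\varphi^2.
\end{equation}
Used with $r^{-1/2}\varphi$ in place of $\varphi$, it absorbs the boundary term in \eqref{eq:spectralB}. By \eqref{eq:slicing},
$$
\int5|\nabla\varphi|^2+(2K+Cr^{-2})\varphi^2\geq\frac12\int|A|^2\varphi^2
$$
on $B$. The same then holds on the double of $B$, whose metric is $C^2$ because $\partial B$ is geodesic.

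Apply \eqref{eq:parallel} on the double, centered at a point of $\Gamma$, with $p=2$ and radius $cL$ for a small $c$. Since $\chi\leq2$, we get $\int|A|^2w^4\leq C$. Step 1 and \eqref{eq:traceB} give
$$
\int_{\partial B}w^4\leq C\bigl(\ell_0+\sqrt{\ell_0L}\bigr).
$$
The right side is much smaller than $L$ for large $r_0$. As $\Gamma$ is connected, it follows that $\ell$ is much smaller than $L$.

Next apply \eqref{eq:parallel} to $\Gamma$ itself. This curve is nontrivial in $H_1(E)$, hence in the homology of the double. So $\chi\leq0$ and $\int|A|^2w^4\leq C\ell/L$. Now \eqref{eq:traceB} gives $\ell\leq C(\ell_0+\sqrt{\ell_0\ell})$, and therefore $\ell\leq C\ell_0$.

\emph{Step 3: the topology of $B$.}
Since $\Gamma$ is nontrivial in $H_1(E)$, the surface $B$ has other boundary circles. Take a curve from $\Gamma$ to $\partial B\setminus\Gamma$ minimizing $\int e^{f_1+f_2}$. The slicing inequality for this curve gives $4\int\varphi'^2\geq\int\hV\varphi^2$ for compactly supported $\varphi$. Its length is therefore at most $s:=C_Mr_j$.

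Apply \eqref{eq:parallel} to $\Gamma$ in the double, with radius $4s$. Take $p$ so large, in terms of $M$, that the numerator is at least $1$. For $t>s$, the set $\{d\leq t\}$ contains a loop crossing $\Gamma$ once, so it has positive genus. Since $\ell/s$ is small, $\chi\leq-1$ on $(s,2s)$ would make $\Xi$ negative. Hence the double is a torus contained in $\{d\leq2s\}$, and $B$ is an annulus.

The same inequality gives $\Area(B)\leq C_M\ell r_j$ and $\int_B|A|^2\leq C_M\ell/r_j$. By \eqref{eq:traceB} with $\varphi=1$, the second circle has length at most $C_M\ell$.

If that circle lay over $T$, the two circles would cancel in $H_1(T)$, which injects into $H_1(E)$. This contradicts the choice of $B$.
\end{proof}

\begin{proposition}\label{prop:matching}
The essential components of $\partial N_j$ are matched in pairs, so that every annulus of Lemma~\ref{lem:annuli} joins a component $T$ to its partner $T'$. The following hold.
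\begin{enumerate}[label=\textup{(\roman*)}]
\item With the boundary orientation of $N_j$, $\deg T'=-\deg T$.
\item Two outer components are never partners.
\item $\|\cdot\|_{T'}\leq M^{1/30}(r_{T'}/r_T)^{1/4}\|\cdot\|_T$.
\end{enumerate}
\end{proposition}

\begin{proof}
Use the weight \eqref{eq:weight}, and let $B_1,B_2$ be annuli for $\alpha_1,\alpha_2$. The total intersection number of $\partial B_1$ and $\partial B_2$ in $\partial\hN$ is zero. The contribution over $T$ is $\pm1$. So their other circles lie over one component $T'$ and have the opposite intersection number there. These circles are short, and Corollary~\ref{cor:torus}(i) shows that $T'$ is a torus. They form a basis of $H_1(T')$, and comparing images in $H_1(E)$ gives (i).

Any other annulus from $T$ to a different component has nonzero intersection number over $T$ with $B_1$ or $B_2$. It must therefore end over $T'$. The same argument applied from $T'$ shows that the relation is symmetric.

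Assertion (ii) follows from \eqref{eq:spectralB} with $\varphi=1$, since $\beta>0$ on outer components.

For (iii), we apply Proposition~\ref{prop:annulus} to $B_i$, with $s=r_j$ and $C_1=2M_0$. Inequality \eqref{eq:H} follows from \eqref{eq:slicing} and \eqref{eq:weight}. The boundary is short by Lemma~\ref{lem:annuli} and \eqref{eq:basis}. The two circles are at distance at least $\eta_0r_j$, while $\Area(B_i)\leq C_Mr_j^{49/25}$, so $t_1\geq1$ for large $r_0$. We obtain
$$
\|\alpha_i\|_{T'}\leq CM^{1/40}(r_{T'}/r_T)^{1/4}\|\alpha_i\|_T,
$$
where $C$ does not depend on $M$. For large $M$, this and \eqref{eq:basis} give (iii).
\end{proof}

\subsection{The volume carried by a torus}

\begin{proposition}\label{prop:volume}
If an essential component $T$ of $\Sigma_j$ has its partner in $\Sigma_{j+1}$, then
$$
\Vol(Z)\geq c\,r_j\Area(T).
$$
\end{proposition}

\begin{proof}
Repeat the proof of \eqref{eq:form}, before smoothing, with gradient coefficient $4$. The integrand on the right of \eqref{eq:form0} becomes
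$$
2|\mathbf a|^2+2|\nabla\varphi|^2\geq\tfrac83|\mathbf p|^2+\tfrac23|\mathbf a|^2.
$$
So we may add to the right side of \eqref{eq:form} the quantity
$$
\mathcal I:=\int_{N_j}\bigl(\tfrac23|\mathbf a|^2+\eps r^{-2}\varphi^2\bigr)+\int_{T\times[0,L_T]}|\nabla\varphi|^2.
$$

Since $T$ is a torus, \eqref{eq:T} with $\varphi=1$ gives $|h|\leq C/r_j$ at some point of $T$. By Proposition~\ref{prop:small}, there is a cutoff $\psi$ equal to $1$ on $T$ such that $|\nabla\psi|+|h|\leq C/r_j$ on its support. The second inequality in \eqref{eq:trace}, with $\zeta=\psi|\varphi|/\rho$, gives
$$
\int_T|\varphi|\leq C\int_{N_j}\bigl(|\mathbf a|+r^{-1}|\varphi|\bigr)\leq C\sqrt{\Vol(Z)\,\mathcal I}.
$$

In the collar over $T$, split $\varphi$ into its mean over each slice and a remainder. Estimate the mean by integrating along the collar. Estimate the remainder by the one-dimensional trace inequality and Corollary~\ref{cor:torus}(ii). The result is
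$$
\int_{T\times\{L_T\}}\varphi^2\leq\Bigl(\frac{C\Vol(Z)}{\Area(T)}+2L_T+Cr_j^{19/20}\Bigr)\mathcal I.
$$

Suppose that the proposition fails with $c$ small. Then the right side is at most $r_j\mathcal I/6$. Hence the form remains positive when $\beta$ is changed to $+1/r_j$ over $T$, and this persists under a fine enough smoothing. Twice the logarithm of its first eigenfunction is an allowed weight, with positive normal derivative over $T$ and over all outer components.

An annulus from Lemma~\ref{lem:annuli} for this weight joins $T$ to its partner, since the intersection argument in Proposition~\ref{prop:matching} does not depend on the smoothing. This contradicts \eqref{eq:spectralB} with $\varphi=1$.
\end{proof}

\subsection{Proof of the volume obstruction}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
Take $a=2M_0r_0$. From now on, constants may depend on $M$ and $r_0$. For small $c$ we have $j_*\geq1$.

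The level $\Sigma_0$ and the domain $Z_0$ lie in $\{|x|>k\}$. Call a component of $\Sigma_0$ \emph{right} or \emph{left} according to the sign of $x$. By Proposition~\ref{prop:matching}(ii), each essential component of $\Sigma_{j+1}$ has its partner in $\Sigma_j$. Following partners downward assigns to each essential component an \emph{ancestor} in $\Sigma_0$, and thereby a side. Let $d_j$ be the sum of the degrees of the right essential components of $\Sigma_j=\partial Z_j$.

We first show that $d_0=\pm1$. For a generic $t\in(\frac14,\frac34)$, the surface $Z\cap\{x=t\}$ bounds a compact domain in $\{x=t\}$ containing the core circle. It is thus homologous in $E$ to a small torus around that circle, and it has degree $\pm1$. The manifold $(Z\setminus Z_0)\cap\{x\geq t\}\subset E$ is a homology between this surface and the right part of $\Sigma_0$.

Let $T_0$ be an essential component of $\Sigma_0$. By Proposition~\ref{prop:small}, some translate $\sigma^{-p}T_0$ lies in a fixed compact subset of $E$. We may take $p\geq k$ if $T_0$ is right, and $p\leq-k$ if it is left. The basis \eqref{eq:basis} has bounded length, so $\sigma_*^{-p}$ takes it to two independent elements of a fixed finite subset of $H_1(E)$. Also, fixed closed $1$-forms spanning $H^1(E;\R)$ are bounded on the compact set. Therefore
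\begin{equation}\label{eq:feet}
C^{-1}|\sigma_*^{-p}v|\leq\|v\|_{T_0}\leq C|\sigma_*^{-p}v|,
\end{equation}
where $|\cdot|$ is the Euclidean norm for the basis $\mathbf y,\mathbf z$.

Suppose that a right and a left component of $\Sigma_j$ are partners in $N_j$. Let $T_0,T_0'$ be their ancestors, with integers $p,p'$. Apply Proposition~\ref{prop:matching}(iii) along the chain from $T_0$ to $T_0'$. The scale factors cancel, leaving
$$
\|\cdot\|_{T_0'}\leq M^{(2j+1)/30}\|\cdot\|_{T_0}\leq Cr_*^{1/15}\|\cdot\|_{T_0}.
$$
For $v=\sigma_*^p\mathbf y$, Lemma~\ref{lem:topology}(i) and \eqref{eq:feet} give $2k\leq p-p'\leq Cr_*^{1/15}$. This is impossible when $r_*^{1/15}\leq ck$ with $c$ small.

Hence partners within one level lie on the same side. By Proposition~\ref{prop:matching}(i), their degrees cancel, and the other degrees pass unchanged to the next level. Thus $d_{j_*}=d_0\neq0$.

It follows that some essential component $T$ of $\Sigma_{j_*-1}$ has its partner in $\Sigma_{j_*}$. Its scale is at least $cr_*$. Applying Proposition~\ref{prop:matching}(iii) down to its ancestor, and then \eqref{eq:feet}, gives
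$$
\operatorname{sys}(T)\geq c\,r_*^{1/4-1/30}.
$$
Loewner's inequality $\Area(T)\geq\frac{\sqrt3}2\operatorname{sys}(T)^2$ and Proposition~\ref{prop:volume} now yield
$$
\Vol(Z)\geq c\,r_*^{3/2-1/15}=c\,r_*^{43/30}.\qedhere
$$
\end{proof}

\section{Proof of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Existence is Proposition~\ref{prop:psc}. Take $\eps$ from Theorem~\ref{thm:obstruction}, and suppose that a complete metric $g$ on $X$ has $R_g>0$ and $C_\infty(g)>\frac34-\eps$.

For any $\delta>0$, smoothing and rescaling the distance function gives a smooth $r$ with $|\nabla r|\leq1$ and $r\geq(1-\delta)d_g(p_0,\cdot)$. If $\delta$ is small, then \eqref{eq:hyp} holds outside a compact set. Since $R_g>0$, adding a large constant to $r$ makes it hold everywhere.

Take $C_0$ from Theorem~\ref{thm:existence}, and then $a$ and $c$ from Theorem~\ref{thm:obstruction}. For a large integer $k$, put $r_*=k^{12}$. Then $r_*^{1/15}=k^{4/5}$, so both theorems apply and give
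$$
c\,r_*^{43/30}\leq C_a\,k\,r_*^{4/3}.
$$
This says that $ck^{6/5}\leq C_ak$, which is false for large $k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The manifold $\R^2\times T^2$ has complete metrics of positive scalar curvature with $C_\infty$ arbitrarily close to $\frac34$ \cite{Chen}. It has no complete metric of uniformly positive scalar curvature \cite{GL}. So (G2) forces $C_4\geq\frac34$. By Theorem~\ref{thm:main}, (G1) forces $C_4\leq\frac34-\eps$.
\end{proof}

\end{document}
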